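# An Optimal Zeroth-order Algorithm for Non-smooth Convex Optimization with Noisy Evaluations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite-difference methods minimize a Lipschitz convex function of $d$ variables to accuracy $\varepsilon$ with $O(d/\varepsilon^2)$ exact evaluations. When each evaluation carries independent noise, the dependence of the complexity on the dimension has remained undetermined: for small $\varepsilon$, the best known upper and lower bounds are of order $d^3/\varepsilon^2$ and $d^{5/2}/\varepsilon^2$. We give an algorithm that uses $\widetilde O(\min\{d^2/\varepsilon^4,\ d^{5/2}/\varepsilon^2\})$ noisy evaluations. This determines the minimax complexity up to logarithmic factors. The algorithm learns the covariance of its sampling directions while it optimizes. It couples a Markov chain that runs at the target accuracy with a procedure that explores a much coarser sublevel set.

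## 1 Introduction

In black-box optimization the objective is accessible only through its values. These often come from an experiment or a randomized simulation, so two evaluations at the same point do not agree.

Without noise, the non-smooth convex case is well understood. The structured method of Rando, Molinari, Villa and Rosasco [1] needs $O(d/\varepsilon^2)$ evaluations, as does the two-point method of [2]. Both subtract values at nearby points. Independent noise does not cancel in such differences, and the resulting guarantee is $O(d^2/\varepsilon^4)$ [3].

A dependence $\varepsilon^{-2}$ can be recovered by adapting the sampling directions to the shape of the objective. The price in dimension has been studied since Nemirovski and Yudin [4]. A long line of work reduced it to $d^3$ [5–10], while the lower bound rose from $d^2$ [11] to $d^{5/2}$ [12].

We show that the exponent is $5/2$. Learning the shape of the sublevel set at level $\varepsilon$ would cost $d^3/\varepsilon^2$ evaluations. We learn it only at level $d^{1/4}\varepsilon$, and then correct the sampling covariance by $\widetilde O(\sqrt d)$ rank-one terms.

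Section 2 describes the problem and the algorithm, Section 3 states the results, and Section 4 concludes. Proofs are in the appendices.

## 2 Problem Setting & Algorithm

Let $\mathbb B^d$ be the Euclidean unit ball.

**Assumption 1.** The function $f:\mathbb B^d\to[-1,1]$ is convex and $1$-Lipschitz. An evaluation at $x\in\mathbb B^d$ returns $f(x)$ plus independent, centered, $1$-sub-Gaussian noise.

We seek $x\in\mathbb B^d$ with $f(x)-\min f\le\varepsilon$. Set $\lambda=\lceil C_0\log(2d/\varepsilon)\rceil$ for a large constant $C_0$. The notation $\widetilde O$ hides powers of $\lambda$, and $Z,Z'$ are independent standard Gaussian vectors.

Lemma 2 extends $f-\min f$ to a convex function $F\ge0$ on $\mathbb R^d$. Write $K_\ell=\{F\le\ell\}$.

**Definition 1.** A pair $(z,\Sigma)$ is *$\ell$-round* if, with $B=\lambda^{16}$,
$$\mathbb E\,F(z+\Sigma^{1/2}Z)\le\ell\qquad\text{and}\qquad \mathbb E\sup_{x\in K_\ell}\langle\Sigma^{-1/2}Z,x\rangle\le Bd .$$

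The algorithm has two parts. The *chain* is a proximal sampler for a smoothing of $F$. Its increments are noisy negative gradients, and we add them into a vector $\theta$. If the chain stays suboptimal, then $\langle\theta,x^*\rangle$ becomes large, where $x^*$ is a minimizer.

The *monitor* tracks a potential that bounds $\sup_{K_\ell}\langle\theta,\cdot\rangle$. It widens the covariance of the chain along the directions in which this potential could grow. This keeps the potential small, so the chain must make progress.

The monitor adapts to all past increments. The following identity makes this adaptivity harmless.

**Lemma 1 (Innovation Lemma).** Let $\phi$ be a centered Gaussian density, and let $u$ have density at most $Ce^{-U}$. Draw $y$ from $\phi(\cdot-u)$, then $u'$ from the density proportional to $e^{-U}\phi(\cdot-y)$. Then $(u',u'-y)$ has density at most $Ce^{-U}\otimes\phi$.

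*Proof.* The density of $y$ is at most $C(e^{-U}*\phi)(y)$. The conditional density of $u'$ is $e^{-U(u')}\phi(u'-y)/(e^{-U}*\phi)(y)$. Multiply the two. ∎

**Algorithm 1.**

1. Set $\Delta=\max\{\varepsilon,d^{-1/4}/10\}$. Find $x_0$ with $F(x_0)\le\Delta$ by one-point gradient descent.
2. While $\Delta>\varepsilon$:
   - set $\ell=10d^{1/4}\Delta$ and compute an $\ell$-round pair (Appendix B.1);
   - run the chain and the monitor from $x_0$ (Appendix B.2), independently $O(\lambda)$ times;
   - replace $x_0$ by the best output and halve $\Delta$.
3. Return the projection of $x_0$ on $\mathbb B^d$.

### 2.1 Related Work

**Exact evaluations.** The rate $d/\varepsilon^2$ is attained in [1, 2], and [1] proposes learning the directions as a topic for further work. Lower bounds for exact values appear in [13, 14].

**Noisy evaluations.** Bounds of the form $\mathrm{poly}(d)/\varepsilon^2$ were obtained by ellipsoid methods [5], annealing [6], kernels [7] and information-theoretic arguments [8]. Second-order methods reach $\widetilde O(d^3/\varepsilon^2)$ [9, 10], the best published bound we know. The lower bound that we match is due to Rajaraman and Han [12]. The sharp rate in dimension one is given in [15].

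**Tools.** We use the proximal sampler [16], Gaussian perturbation of the leader [17] and multilevel Monte Carlo [18]. Lemma 1 is an analogue of Burke's output theorem [19]. Gaussian width serves as a potential in convex body chasing [20]. The existence of positions as in Definition 1 is closely related to the estimates of Bizeul and Klartag [21]. We need to compute such a position, and we give a direct construction.

## 3 Main Results

**Theorem 1 (Upper bound).** Under Assumption 1, for every $d\ge1$ and $\varepsilon\in(0,1)$, Algorithm 1 returns an $\varepsilon$-minimizer with probability at least $2/3$ using
$$\widetilde O\Big(\min\Big\{\frac{d^2}{\varepsilon^4},\ \frac{d^{5/2}}{\varepsilon^2}\Big\}\Big)$$
evaluations.

The next statement is not new. We include a short proof for completeness.

**Theorem 2 (Lower bound [12]).** There is $c>0$ such that, for $d\ge1/c$, $e^{-cd}\le\varepsilon\le c$ and standard Gaussian noise, every algorithm with this guarantee needs $c\min\{d^2/\varepsilon^4,d^{5/2}/\varepsilon^2\}$ evaluations.

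Theorem 1 follows from two propositions. In both, $10\Delta\le\ell\le1$, and a point $x_0$ with $F(x_0)\le\Delta$ is given.

**Proposition 1 (Rounding).** From a $2\ell$-round pair, $\widetilde O(d^3/\ell^2)$ evaluations produce an $\ell$-round pair with probability $1-O(\lambda^{-2})$.

**Proposition 2 (Descent).** From an $\ell$-round pair,
$$\widetilde O\Big(\frac{d^3}{\ell^2}+\frac{d^2\ell^2}{\Delta^4}\Big)$$
evaluations produce $x$ with $F(x)\le\Delta/4$ with probability at least $1/2$.

**Discussion.** The two terms in Proposition 2 are the costs of the monitor and of the chain. They balance at $\ell\asymp d^{1/4}\Delta$.

In terms of a budget $n$, the minimax error is $\min\{1,\ d^{1/2}n^{-1/4},\ d^{5/4}n^{-1/2}\}$ up to logarithms. Thus isotropic directions are optimal up to $n\asymp d^3$. Beyond that budget, learned directions improve the rate. For small $\varepsilon$, Theorem 1 saves a factor $\sqrt d$ over [9, 10], and it has no lower-order term.

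## 4 Conclusion

Up to logarithms, noisy zeroth-order minimization of Lipschitz convex functions on the ball has complexity $\min\{d^2/\varepsilon^4,d^{5/2}/\varepsilon^2\}$. It would be useful to find a simpler method with this rate, and to determine the minimax cumulative regret in the same model.

## Appendix A. Auxiliary Results

**Notation.** The symbols $C,c,\lesssim$ refer to absolute constants, and $\|x\|_A^2=x^\top Ax$. By adding dummy variables, we assume that $d$ exceeds a sufficiently large power of $\lambda$. This changes the bounds by polylogarithmic factors only.

All quantities below are bounded by a fixed power of $d/\varepsilon$, up to Gaussian tails. Events and errors of size $e^{-c\lambda}$ are therefore called *negligible* and are ignored.

**Standard facts.** Let $\pi\propto\exp(-V-\|\cdot-y\|^2/2h)$ with $V$ convex.

- The law $\pi$ has covariance at most $hI$. It satisfies the Poincaré and concentration inequalities of $N(0,hI)$, and $W_2^2(\cdot,\pi)\le2h\,\mathrm{KL}(\cdot\|\pi)$.
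- Two such laws with centers $y,y'$ can be coupled within distance $\|y-y'\|$, by synchronous coupling of Langevin diffusions.
- (Maurey–Pisier) For convex $\varphi$, $\mathbb E\varphi(R(Z)-\mathbb ER)\le\mathbb E\varphi(\frac\pi2\nabla R(Z)Z')$.

**Boosting.** Suppose an estimate is accurate and passes a test with probability $0.9$. Repeat it $O(\lambda)$ times, and keep a candidate that passes the test and is close to a majority of the others. The failure probability becomes negligible and the error at most triples.

### A.1 Extension and sampling

**Lemma 2.** With $r=\max\{1,\|x\|\}$, the function $F(x)=f(x/r)+2(2r+1/r-3)-\min f$ is convex and $5$-Lipschitz. Moreover $F(x)\ge f(x/r)-\min f+2(r-1)$.

*Proof.* For convexity it suffices to treat $f=\langle a,\cdot\rangle$ with $\|a\|\le1$. For $r>1$, the Hessian has radial entry $4/r^3$, tangential block at least $I/r$, and mixed block of norm at most $1/r^2$. So it is positive semidefinite. Across the sphere, the radial derivative jumps from at most $1$ to $2$. The other claims are immediate. ∎

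A *smoothing of radius $\kappa\le1$* is a function $g(x)=\mathbb EF(Lx+\mu+N)$ with $\min g\lesssim1$, where $N$ is centered Gaussian with covariance at least $\kappa^2LL^\top$. Gaussian integration by parts and $F\ge0$ give, up to negligible terms,
$$\|\nabla g\|\lesssim\min\{1,\sqrt\lambda\,g\}/\kappa,\qquad\|\nabla^2g\|\lesssim\min\{1,\lambda g\}/\kappa^2.\tag{1}$$

Clip an observation at $M=C\sqrt\lambda$, and round it at random to a sign whose mean is the clipped value divided by $M$. Given $\min f$ to within $\ell/2$, the average of $n_0=C\lambda^2/\ell^2$ such signs tests whether $g(x)$ exceeds about $3\ell$.

The probability that this test fires is an increasing binomial tail in $g(x)$. We denote it by $\psi_\ell'(g(x))$ and set $\psi_\ell(0)=0$. After a negligible modification, $\psi_\ell$ is convex, $\psi_\ell'=0$ on $[0,2\ell]$, $\psi_\ell'=1$ on $[4\ell,\infty)$, and $\psi_\ell''\lesssim\sqrt\lambda/\ell$.

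**Lemma 3 (Sampler).** Let $b\ge d$, $h\ge1/d$, $\Gamma=\widetilde O(1)$, and $W=V+\|\cdot-y\|^2/2h$ with $V=b\psi(g)$. Assume one of the following:

- $\psi$ is the identity;
- $\psi=\psi_\ell$, $b\ell\ge d$, and $\|x-y\|\le hb\ell\lambda/\kappa$ on $\{g\le7\ell\}$.

Then $\widetilde O(hb^2/\kappa^2)$ evaluations produce $\hat x$ and $\check x$, each within squared $W_2$ distance $h/\Gamma$ of $\pi\propto e^{-W}$. For every polynomially bounded $z$,
$$\mathbb E\|\hat x-z\|^2/2h+\mathbb EW(\check x)\le W(z)+Cd.\tag{2}$$

*Proof.* **One step.** Let $g_1$ be the part of $g$ that smooths $f(x/r)$. The gradient of $g-g_1$ is known. Let $\varsigma$ be the sign obtained from $f(\cdot/r)$ at the perturbation $\kappa LZ$, plus the remaining smoothing noise.

Then $\mathbb E[\varsigma Z]=\kappa\nabla g_1/M$, and $\varsigma Z$ has density at most $2$ relative to $Z$. Hence its centered version is within $W_2$ distance $\sqrt2$ of $Z$.

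Fix a large $H=\widetilde O(1)$ and put $\gamma=2(\kappa/MHb)^2$. Using the vector $-\sqrt{2\gamma}(\varsigma Z+\sqrt{H^2-1}\,Z')/H$, one evaluation implements
$$x_{t+1}=x_t-\gamma\big(bI_t\nabla g(x_t)+(x_t-y)/h\big)+\sqrt{2\gamma}(Z_t+e_t).$$
Conditionally on the past, $Z_t$ is standard Gaussian, $\mathbb Ee_t=0$ and $\mathbb E\|e_t\|^2\le2/H^2$.

In the first case $I_t=1$. In the second, $I_t$ is the outcome of the test above, refreshed every $n_0$ steps, and we use pure Gaussian noise when $I_t=0$. Start at $y$ and make $n=C\lambda h/\gamma$ steps. Output $\hat x=x_n$, and $\check x=x_t$ with probability proportional to $(1-\gamma/h)^{n-t}$, $t<n$.

**Coupling.** Let $X_t$ be the unadjusted Langevin chain for $W$ driven by $Z_t$. For a $\beta$-smooth, $h^{-1}$-strongly convex potential and $\gamma\le1/\beta$, [22] gives
$$W_2^2(X_t,\pi)\le(1-\gamma/h)^tW_2^2(X_0,\pi)+2\beta hd\gamma.$$
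By (1), $\beta\lesssim b\lambda^2/\kappa^2+1/h$, so the last term is at most $h/H$. By convexity of $g$,
$$\langle bI_t\nabla g(x_t)-\nabla V(X_t),x_t-X_t\rangle\ge b\big(I_t-\psi'(g(X_t))\big)\big(g(x_t)-g(X_t)\big).\tag{3}$$
In the first case the right side is zero.

In the second case, a block of $n_0$ steps lasts time $\tau=n_0\gamma\lesssim\lambda(\kappa/Hb\ell)^2$. While $g\le7\ell$, (1) and Taylor's formula bound the change of $g$ over a block, for either chain, by
$$\lambda^C\big(\ell\sqrt\tau/\kappa+\tau(b\ell^2+d\ell)/\kappa^2\big)\lesssim\lambda^C/(Hb).$$
In particular, $I_t=1$ whenever $g(x_t)\ge5\ell$. So clipping both values of $g$ at $5\ell$ does not increase the right side of (3). The clipped expression has nonnegative expectation at the start of a block, because $\psi'$ is increasing. It varies by at most $\lambda^C/H$ within the block.

In both cases, therefore,
$$\mathbb E\|x_{t+1}-X_{t+1}\|^2\le(1-\gamma/h)\mathbb E\|x_t-X_t\|^2+\gamma\lambda^C/H.$$
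This proves the first claim.

**Inequality (2).** The same block argument gives $\mathbb E[bI_t(g(x_t)-g(z))]\ge\mathbb EV(x_t)-V(z)-1$. Thus
$$\mathbb E\|x_{t+1}-z\|^2\le(1-\gamma/h)\mathbb E\|x_t-z\|^2-2\gamma\,\mathbb E[W(x_t)-W(z)]+C\gamma d.$$
Unrolling the recursion proves (2). ∎

### A.2 The potential of the monitor

Fix an $\ell$-round pair. Choose coordinates in which it is $(z,I)$ and $x_0=0$, and put $K=K_\ell$. The width bound implies that $K$ has radius $O(Bd)$. Set
$$k=\lceil\sqrt d\rceil,\quad\delta=\lambda^{-20},\quad\delta_0=\delta/\lambda^2,\quad\zeta=\delta/1000,\quad\varrho=\lambda^{200},\quad\mathcal B=\varrho^2d/\delta^3,\quad\mathcal N=\mathcal B/k.$$

A *state* consists of:

- vectors $\theta$ and $c$;
- a matrix $\Sigma\succeq I$, with $A=\Sigma^{-1}$;
- a covariance $Q$ with $\varrho^2A\preceq Q\preceq2\varrho^2A$;
- a function $V=b\psi_\ell(g)$.

Initially $\theta=c=0$, $\Sigma=I$, $Q=\varrho^2I$, $b\ell=\lambda\mathcal B$ and $g(x)=\mathbb EF((x+z+Z)/2)$. Note that $g\le\ell$ on $K$.

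For $Y\sim N(0,Q)$, define a probability density and a potential by
$$\pi_Y(x)=\exp\big(\langle\theta+Y,x\rangle-V(x)-\|x-c\|_A^2/2k-\Lambda(Y)\big),\qquad\Phi=\mathbb E\Lambda(Y).$$
Let $m_Y$ be the mean of $\pi_Y$, and let $m=\mathbb Em_Y$. A state is *plain* if $Q=\varrho^2A$. For any state, $G$ denotes the maximum over $c$ of the plain potential with the same $\theta,\Sigma,V$.

*Local coordinates* are those in which $\Sigma=I$. We use them from Lemma 4 onward unless we say otherwise. There we put $J=\mathbb E\,\mathrm{Cov}(\pi_Y)/k$, so that
$$0\preceq J\preceq I,\quad\nabla_c\Phi=\frac{m-c}k,\quad\nabla_c^2\Phi=-\frac{I-J}k,\quad\mathbb E[m_YY^\top]=kJQ.\tag{4}$$
The potential is nearly flat in $c$ along eigenvectors of $J$ with eigenvalue close to $1$.

**Lemma 4.**

(a) If two states differ only in $\theta$ and $c$, then $\|J-J'\|\le(\mathbb E\|m_Y-m_Y'\|^2)^{1/2}/\varrho k$. If $\theta=\theta'$, this is at most $\|c-c'\|/\varrho k$.

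(b) If $\|m-c\|\le\lambda^3k$ and $J\preceq(1-\delta_0/2)I$, then $\Phi$ has a maximizer within distance $4\lambda^3k/\delta_0$ of $c$. Its maximum exceeds $\Phi$ by at most $2\lambda^6k/\delta_0$.

(c) Change only $A$ and $Q$, to $A'\preceq A$ and $Q'\preceq Q$. With $X=Q^{-1/2}(Q-Q')Q^{-1/2}$ and $x\sim\pi_Y$,
$$\Phi'-\Phi\ge\mathbb E\|x-c\|^2_{A-A'}/2k-\tfrac k2(1+\|X\|)\operatorname{tr}((Q-Q')J).$$

(d) For fixed $\theta$ and $V$, the quantity $G-\frac12\log\det\Sigma$ is nonincreasing in $\Sigma$.

*Proof.* Part (a) follows from the last identity in (4). For (b), part (a) shows that the curvature is at least $\delta_0/4k$ within distance $\delta_0\varrho k/4$ of $c$.

For (c), couple $Y'=Q^{1/2}(I-X)^{1/2}Q^{-1/2}Y$. Bound $\Lambda'(Y')-\Lambda(Y)$ from below by Jensen's inequality under $\pi_Y$. Then use (4) and $(I-X)^{1/2}-I\succeq-(1+\|X\|)X/2$.

For (d), note that $m=c$ at the maximizer. The derivative of $G$ in the direction $uu^\top$ is therefore
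$$\mathrm{Var}\langle u,x\rangle/2k-\varrho^2k\,u^\top Ju/2.$$
The Gaussian Poincaré inequality bounds the variance by $(\varrho^2k^2+k)u^\top Ju$. So the derivative is at most $\|u\|^2/2$. ∎

**Widening.** Call $x$ *good* if $V(x)-\langle\theta,x\rangle\le b\ell$. This can be tested, with margin $b\ell/2$, using $\widetilde O(\ell^{-2})$ evaluations.

Put $\kappa=dk/(\lambda^3\mathcal B\mathcal N)$ and $a=\kappa\lambda/k$. For good $x,x'$ and $\sigma\le1/k$, *widening along* $w=\sigma(x'-x)$ means
$$\Sigma\leftarrow\Sigma+ww^\top,\qquad g\leftarrow\mathbb Eg(T\cdot+\kappa sw),\qquad b\leftarrow b/(1-a).$$
Here $s\sim N(0,1)$, $Tv=(1-a)v+a\bar x$ and $\bar x=(x+x')/2$. In local coordinates, $g$ remains a smoothing of radius $\kappa$, and $1/\kappa=\widetilde O(1)$.

A state is *regular* if $\Phi\ge-\mathcal B$, $G\le\mathcal B$, and at most $\mathcal N$ widenings have been made.

**Lemma 5.** After at most $\mathcal N$ widenings, $V=0$ on $K$ and
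$$\sup_{V=0}\langle\theta,\cdot\rangle\le G+C\lambda d.\tag{5}$$
In a regular state, the following also hold.

(a) $\Phi\lesssim\max\{G,\varrho\lambda Bd\}$, and good points satisfy $g\le7\ell$.

(b) $k\operatorname{tr}J\le d$ and $\mathbb E\Lambda(2Y)-\Phi\lesssim\varrho Bd$.

(c) Lemma 3 applies to $\pi_Y$, at cost $\widetilde O(kd^2/\ell^2)$ per sample. An average of samples $\check x$ passes the goodness test with probability $0.99$. This remains true if $c$ is moved by at most $\varrho k$.

(d) The change of $V$ in one widening raises $V$ pointwise, and raises $G$, by at most $d/\mathcal N$.

*Proof.* By convexity, a widening gives $g_{\rm new}\le(1-a)g+Ca\ell$. Since $a\mathcal N\le1/\lambda$, we keep $g\le3\ell/2$ on $K$. For (5), place $c$ at a zero of $V$, use $\Phi\ge\Lambda(0)$, and integrate over a ball of inverse polynomial radius.

(a) By Jensen's inequality, $\{g\le7\ell\}\subseteq C(K-K)$. On this set, the supremum of $|\langle Y,\cdot\rangle|$ has mean $O(\varrho Bd)$, and it is at most $\varrho\lambda Bd$ outside a negligible event.

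Let $h_0=\sup_{V=0}\langle\theta+Y,\cdot\rangle$, so that $h_0\lesssim\mathcal B$. Shrink any $x$ toward $0$ until $g\le2\ell$, and use $V\ge b(g-4\ell)$. This gives
$$\langle\theta+Y,x\rangle\le h_0\max\{1,2g(x)/\ell\}\le V(x)/2+10h_0.\tag{6}$$
The same holds with $0$ or $2Y$ in place of $Y$. Part (a) follows.

(b) Since $\Phi\ge-\mathcal B$, some typical $Y$ has $\Lambda(Y)\ge-2\mathcal B$. By (6), there is then a point $x_1\in\{g\le7\ell\}$ with
$$V(x_1)-\langle\theta,x_1\rangle+\|x_1-c\|^2/2k\lesssim\mathcal B.$$
So $\Lambda(Y)$ and $\Lambda(2Y)$ are at least $-C\mathcal B$ for all typical $Y$. By (6) and $b\ell\ge\lambda\mathcal B$, both $\pi_Y$ and $\pi_{2Y}$ give negligible mass to $\{g>7\ell\}$.

Hence $\mathbb E\langle Y,m_Y\rangle$ and $\mathbb E\langle Y,m_{2Y}\rangle$ are $O(\varrho Bd)$. Part (b) follows from (4) and the convexity of $\Lambda$.

(c) The center in Lemma 3 is $y=c+k(\theta+Y)$. By (1),
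$$\|m_Y-y\|/k=\|\mathbb E_{\pi_Y}\nabla V\|\lesssim b\ell\sqrt\lambda/\kappa.$$
The set $\{g\le7\ell\}$ has diameter $O(Bd)$. So the hypothesis of Lemma 3 holds, even if $\theta$ is moved by at most $d$.

Apply (2) at $x_1$ and use (6). The convex function $V-\langle\theta,\cdot\rangle\ge-C\mathcal B$ then has expectation $O(\mathcal B)$ at $\check x$. Markov's inequality gives (c).

(d) The pointwise bound is $V_{\rm new}\le V+Cab\ell$. Conversely, $V_{\rm new}\ge(V\circ T)/(1-a)$ by Jensen's inequality.

Put $R=V-\langle\theta+Y,\cdot\rangle$, so that $R\ge-C\mathcal B$. Goodness gives $\langle\theta,\bar x\rangle\ge-b\ell$. Hence
$$V_{\rm new}(x)-\langle\theta+Y,x\rangle\ge\frac{R(Tx)+a\langle\theta+Y,\bar x\rangle}{1-a}\ge R(Tx)-Cab\ell.$$
Since $T$ is a contraction, a change of variables gives $\Phi_{\rm new}(c)\le\Phi(Tc)+Cab\ell$ for the plain potentials. Finally, $Cab\ell\le d/\mathcal N$. ∎

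### A.3 Removing flat directions

An *episode* starts from a plain state with matrix $\Sigma_0$. During the episode, we tie $Q$ to $\Sigma$ by
$$Q=\varrho^2\Big[(1-\delta\beta)\Sigma^{-1}+\delta\sum_{i=0}^{\lambda-1}(\Sigma+2^i\Sigma_0)^{-1}\Big],\qquad\beta=\sum_{i=0}^{\lambda-1}\frac1{1+2^i}.\tag{7}$$
This is plain at $\Sigma=\Sigma_0$ and decreasing in $\Sigma$. In local coordinates, $Q=\varrho^2(I+\delta E)$ with $0\preceq E\preceq\lambda P$, where $P=I-\Sigma_0\preceq I$.

In Lemmas 6 and 7, $V$ is held fixed. Its changes are accounted for by Lemma 5(d).

**Lemma 6.** If $\|u\|=1$ and $u^\top Ju\ge1-3\zeta$, then adding $\delta^2uu^\top$ to $\Sigma$ raises $\Phi$ by at least $\delta^3\varrho^2k/10$.

*Proof.* Let $R_i=(I+2^i\Sigma_0)^{-1}$. By the Sherman–Morrison formula,
$$Q-Q'\preceq\varrho^2\delta^2\Big[(1-\delta\beta)uu^\top+\delta\sum_iR_iuu^\top R_i\Big].$$
By (4), $\mathrm{Var}\langle u,x\rangle\ge k^2u^\top JQJu$. Also $\|Ju-u\|^2\le3\zeta$. Lemma 4(c) now gives
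$$\Phi'-\Phi\ge\frac{\varrho^2k\delta^2}2\Big[\delta\sum_iu^\top(R_i-R_i^2)u-6\zeta-4\delta\lambda\sqrt\zeta-C\delta^2\Big].$$
For each eigenvalue $\nu$ of $\Sigma_0$, some $2^i\nu$ lies in $[1,2]$. Hence $\sum_i(R_i-R_i^2)\succeq\frac29I$. ∎

The *mass* $p$ of an episode is $\delta^2$ times its number of widenings. At its end, $P=\sum_iw_iw_i^\top$, where the $w_i$ are the vectors added, and $\operatorname{tr}P\le p$.

To *close* the episode, compute vectors $z_i$ with $\|z_i-Jw_i\|\le\delta^3\|w_i\|$.

- If $\sum_i\langle w_i,z_i\rangle>p/(200\lambda)$, the episode is *heavy*. Widen along every $\delta^{1/4}z_i$.
- Otherwise it is *light*, and no widening is made.

In both cases, reset $Q$ to its plain value.

**Lemma 7.** Suppose $\|m-c\|\le5k$ and $J\preceq(1-\delta_0)I$ before closing.

(a) Closing a light episode lowers $\Phi$ by at most $\delta\varrho^2kp/100$.

(b) Closing a heavy episode lowers $\Phi$ by at most $\varrho^2kp$, and lowers $G$ by at least $\delta^2\varrho^2kp$.

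*Proof.* The bounds on $\Phi$ follow from Lemma 4(c) and $E\preceq\lambda P$.

To bound $G$, move $c$ to the maximizer of the current $\Phi$, for the analysis only. By Lemma 4(a,b), we then have
$$m=c,\qquad J\preceq(1-\delta_0/2)I,\qquad\operatorname{tr}(PJ)\ge p/(400\lambda).$$
Lemma 4(c) gives
$$G\ge\Phi-\tfrac12\varrho^2k\,\delta(1+\delta\lambda)\operatorname{tr}(EJ).\tag{8}$$

Let $\eta=\sqrt\delta$ and $0\preceq S\preceq I$. We bound the plain potential $\Phi'$ with matrix $\Sigma'=I+\eta S$ at an arbitrary center $c'$. Define the convex function $\Psi$ by
$$e^{-\Psi}=e^{\langle\theta,\cdot\rangle-V}*N(0,kI),$$
and define $\Psi'$ likewise with $k\Sigma'$. Completing the square,
$$\Phi=\tfrac k2\operatorname{tr}Q-\mathbb E\Psi(c+kY)+\tfrac d2\log(2\pi k).$$
The analogous formula holds for $\Phi'$.

Put $q=\nabla\Psi(c+kY)=Y-(m_Y-c)/k$. Then $\mathbb Eq=0$ and $\mathbb E[qY^\top]=(I-J)Q$. Since $\Psi$ lies above its tangent, for every $v$,
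$$\Psi'(v)\ge\Psi(c+kY)+\langle q,v-c-kY\rangle-\tfrac12k\eta\,q^\top Sq.$$
Apply this at
$$v=c'+kQ^{1/2}(I+X)^{1/2}Q^{-1/2}Y,\qquad X=Q^{-1/2}(\varrho^2\Sigma'-Q)Q^{-1/2}.$$
This $v$ has the law $N(c',\varrho^2k^2\Sigma')$ that appears in $\Phi'$. The center $c'$ drops out because $\mathbb Eq=0$. Using $(I+X)^{1/2}-I\succeq(X-X^2)/2$, we obtain
$$\Phi'-\Phi\le\frac{\varrho^2k}2\Big[-\delta\operatorname{tr}(EJ)-(\eta-2\eta^2)\operatorname{tr}(S(I-J))+\frac\eta{\varrho^2}\mathbb E\,q^\top Sq+2\delta^2\operatorname{tr}E^2\Big]+\operatorname{tr}S.$$

The Hermite expansion gives $\mathrm{Var}\,\varphi(Z)\le\frac12(\mathbb E\|\nabla\varphi\|^2+\|\mathbb E\nabla\varphi\|^2)$. The Jacobian of $q$ in $Y$ lies between $0$ and $I$ and has mean $I-J$. So
$$\mathbb E\,qq^\top\preceq\varrho^2(1+\delta\lambda)(I-J)(I-J/2).$$
Combining these bounds with (8),
$$G'-G\le\frac{\varrho^2k}2\Big[\eta\operatorname{tr}\big(S(I-J)(3\eta I-J/2)\big)+3\delta^2\lambda^2p\Big]+\operatorname{tr}S.\tag{9}$$

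Take $S$ to be $\sum_iz_iz_i^\top$ with its eigenvalues truncated at $1$. It is within nuclear distance $C\delta^3p$ of $JPJ$. For $0\le\nu\le1-\delta_0/2$,
$$\nu^2(1-\nu)(3\eta-\nu/2)\le-\delta_0\nu^3/8+C\eta^3.$$
By Jensen's inequality, $\operatorname{tr}(PJ^3)\ge p/(400\lambda)^3$. The bracket in (9) is therefore at most
$$\big(-\delta^{3/2}/(C\lambda^{5})+C\delta^2\lambda^2\big)p\le-4\delta^2p.$$
By Lemma 4(d), undoing the truncation costs at most $p$. ∎

### A.4 Estimation

A *sample* is one output $\check x$ of Lemma 3 for some $\pi_Y$. Put $\rho=\delta^3\varrho k/10$.

**Lemma 8.** In a regular state, each of the following takes $\widetilde O(1)$ samples and fails with negligible probability.

(a) Given a unit vector $u$, find good $x,x'$ with $\|(x'-x)/\rho-Ju\|\le\delta^3$.

(b) (*Probe.*) Either certify $J\preceq(1-\delta_0)I$, or find good $x,x'$ with $\|x'-x\|\ge\rho/2$ whose direction $u$ satisfies $u^\top Ju\ge1-3\zeta$.

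(c) Given $\|\xi\|\le d$, distinguish $\mathsf H(\xi)\le\lambda^2k$ from $\mathsf H(\xi)\ge2\lambda^2k$, where $\mathsf H(\xi)=\mathbb E\|m_{Y+\xi}-m_Y\|$.

*Proof.* (a) Average pairs of samples with centers $c$ and $c+\rho u$ and a common $Y$. By Lemma 5(b), each difference has second moment $O(\rho^2)$. By Lemma 4(a), its mean is within $\delta^3\rho/5$ of $\rho Ju$. Now boost, using Lemma 5(c).

(b) Start at $w_0=0$ and set $w_{t+1}=(1+\zeta/8)(X_t'-X_t)$. Here $X_t$ and $X_t'$ are samples with centers $c$ and $c+w_t$, and a common fresh $Y$. Run at most $t_0=\lceil9\zeta^{-1}\log(64\rho/\sqrt k)\rceil$ steps, and stop if $\|w_t\|>\rho$.

Apply (a) to the direction of each iterate. Return the resulting pair if the estimated Rayleigh quotient is at least $1-2\zeta$. Such an answer is valid, because multiplication by $J$ does not lower a Rayleigh quotient.

Suppose a unit eigenvector $u$ has eigenvalue above $1-\delta_0$. Compare two runs with exact samples, started at $0$ and at $\sigma u$, where $\sigma=\sqrt k/4$. From time $1$ on, their laws have KL divergence at most $1/32$, hence total variation distance at most $1/8$.

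Couple the runs so that their difference, divided by $(1+\zeta/8)^t$, has norm at most $\sigma$. While both stay in the ball of radius $2\rho$, the expected $u$-component of this normalized difference drops by at most $(\delta_0+\delta^3)\sigma$ per step. So, with probability $0.8$, this component is at least $\sigma/2$ at time $t_0$ or at the first exit. On that event one of the runs exits.

The run from $0$ therefore exits with probability at least $1/3$. The sampling error is $\sqrt{k/\Gamma}$ per step, and it is amplified by at most $C\rho/\sqrt k$. For large $\Gamma=\widetilde O(1)$, the actual run thus leaves the ball of radius $\rho$ with probability at least $1/4$.

On the other hand, while $\|w_t\|\le\rho$ and $w_t^\top Jw_t\le(1-\zeta)\|w_t\|^2$, cocoercivity of $c\mapsto m_Y$ gives $\mathbb E[\|w_{t+1}\|^2\mid w_t]\le\|w_t\|^2+Ck^2$. Exiting before meeting a Rayleigh quotient above $1-\zeta$ has probability at most $Ct_0k^2/\rho^2\le1/8$.

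So one run returns a pair with probability at least $1/10$. If $C\lambda$ runs return nothing, we certify.

(c) By Gaussian concentration, $\|m_{Y+\xi}-m_Y\|$ has standard deviation $O(\varrho k)$. Comparing $\mathbb E\langle Y,m_{Y+\xi}\rangle$ with $\mathbb E\langle Y,m_Y\rangle$ in (4) gives $\mathbb E\operatorname{tr}\mathrm{Cov}(\pi_{Y+\xi})\lesssim d+k\mathsf H$.

Thus the distance between two samples with a common $Y$ has mean $\mathsf H+O(k+\sqrt{k\mathsf H})$ and variance $O(\varrho^2k^2+k\mathsf H)$. A median of means decides. ∎

Number the successive states. The monitor changes $c$ only by setting it to an estimate $\hat m$ with $\|\hat m-m\|_A\le k$. The matrices $Q$ and $A$ only decrease.

For $i<j$, couple $Y_i=Y_j+{}$an independent Gaussian vector. Let $\mathcal V_{ij}$ be the variance, in the norm of $A_j$, of the difference between the two corresponding means $m_Y$. Put $v_t=1+\|m_t-c_t\|_{A_t}/k$. Let $n_{ij}$ count the widenings made between states $i$ and $j$, together with those of the episodes closed in between.

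**Lemma 9.** Along regular states,
$$\mathcal V_{ij}/k^2\lesssim\big(\Phi_j-\Phi_i-\langle\theta_j-\theta_i,m_i\rangle\big)_+/k+\lambda\varrho^2n_{ij}+v_j\sum_{t=i}^jv_t.$$

*Proof.* We have $\operatorname{rank}(Q_i-Q_j)\lesssim\lambda n_{ij}$ and $V_j-V_i\le kn_{ij}$. Expanding the KL divergence from the law at state $i$ to the law at state $j$, and using (4),
$$\mathbb E\,\mathrm{KL}\le\Phi_j-\Phi_i-\langle\theta_j-\theta_i,m_i\rangle+C\lambda\varrho^2kn_{ij}+\|m_i-c_j\|_{A_j}^2/2k.$$
The transport inequality gives $\mathcal V_{ij}+\|m_i-m_j\|_{A_j}^2\le2k\,\mathbb E\,\mathrm{KL}$. Finally,
$$\|m_i-c_j\|_{A_j}^2-\|m_i-m_j\|_{A_j}^2\le2\|m_j-c_j\|_{A_j}\|m_i-c_j\|_{A_j}\lesssim k^2v_j\sum_{t=i}^jv_t.\qquad∎$$

**Tracking the mean.** Estimate $m_0$ directly. One sample has variance $O(\varrho^2kd)$, so $\widetilde O(k)$ samples give accuracy $k/2$.

Give each new state $j$ a fresh level $r\ge1$, with probability $2^{-r}$. State $0$ has infinite level. The *parent* of $j$ is the latest earlier state $i$ of higher level. Set $\hat m_j$ equal to $\hat m_i$ plus an estimate of $m_j-m_i$ with accuracy $k/(2\lambda)$. A state has at most $\lambda$ ancestors, so $\|\hat m_j-m_j\|_{A_j}\le k$.

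Each such estimate is a difference of good averages of coupled samples. It takes $\widetilde O(1+\mathcal V_{ij}/k^2)$ samples. The sample size can be chosen from $O(\lambda)$ pilot pairs, which determine $\sqrt{\mathcal V_{ij}}$ to within $O(\varrho k)$ by Gaussian concentration.

## Appendix B. Proofs of Main Results

### B.1 Proof of Proposition 1

Write $K=K_\ell$, and let $h_K$ be its support function. For a centered random vector $X$, put
$$|X|_*=\inf\{t>0:\ \mathbb EF(z+X/t)\le\ell\text{ for some }z\}.$$
This is sublinear and monotone in the convex order. If $\mathbb EF(z+X)\le t\ell$ with $t\ge1$, then $|X|_*\le t$.

In the coordinates of the current matrix, with origin $x_0$, let $\chi=|Z|_*$ and $\omega=\mathbb Eh_K(Z)$. Initially $\chi\le2$ and $\omega\le Bd$. We enlarge the matrix in $\lambda$ rounds. Throughout, $K$ has radius at most $R_0=CBd$ and $\chi\lesssim\lambda^6$.

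**One round.** Let $V=(d/\ell)\mathbb EF(\cdot+\lambda^{-7}Z)$. Then $V\le d$ on $K'=(K+z)/2$ for some $z\in K$. Let $m(y)$ and $J(y)$ be the mean and covariance of the law proportional to $\exp(-V-\|\cdot-y\|^2/2)$.

Put $\tau=\lambda^{-2}$ and $n=\lceil R_0^2/d\rceil$. Starting from $y_0=0$, let $y_{t+1}$ be the output $\hat x$ of Lemma 3 with center $y_t+\tau Z_t$. Define
$$\bar m(Z)=\frac1n\sum_{t<n}m(y_t+\tau Z),\qquad\bar q(Z)=\frac1n\sum_{t<n}(y_t+\tau Z)-\bar m(Z).$$
We claim that, with probability $1-O(\lambda^{-3})$,
$$\mathbb E_ZF(\bar m)\le\lambda^3\ell,\qquad\mathbb E_Zh_K(\bar q-\mathbb E_Z\bar q)\le\lambda^3d.\tag{10}$$

For the first bound, sum (2) along the run. The expected average of $W(\check x)$ is $O(d)$. The same holds for exact samples, since $\mathbb E_\pi W\le\min W+d$ for convex $W$. Jensen's and Markov's inequalities conclude.

For the second bound, $q=y-m(y)$ is the mean of $\nabla V$. Convexity and integration by parts give
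$$h_{K'}(q)\le2d+\langle q,m(y)\rangle\le2d+\tfrac12(\|y\|^2-\|m(y)\|^2).$$
Along the run, the last term telescopes in expectation, up to $O(d)$ per step. The increments $y_{t+1}-y_t$ telescope too, so
$$\mathbb E\|\mathbb E_Z\bar q\|\lesssim R_0/n+\sqrt{d/n}+\Gamma^{-1/2}\lesssim d/R_0.$$
Hence the nonnegative quantity $\mathbb E_Zh_K(\bar q-\mathbb E_Z\bar q)$ has expectation $O(d)$. This proves (10).

**Linearization.** Let $\bar J(Z)=\frac1n\sum_{t<n}J(y_t+\tau Z)$ and $\bar J=\mathbb E_Z\bar J(Z)$. Write
$$\bar m-\mathbb E_Z\bar m=\tau\bar JZ+R,\qquad\bar q-\mathbb E_Z\bar q=\tau(I-\bar J)Z-R.$$
The derivative of $J$ is the symmetric tensor of third central moments. The Poincaré inequality gives $\|\partial_uJ\|_F\le2\|u\|$, hence $\sum_i(\partial_iJ)^2\preceq4I$.

By the Maurey–Pisier and noncommutative Khintchine inequalities and Gaussian concentration, $\|\bar J(Z)-\bar J\|\lesssim\tau\sqrt\lambda$ outside a negligible event. A second use of Maurey–Pisier shows that $R$ and $-R$ are dominated in the convex order by $C\tau^2\sqrt\lambda\,Z$, up to negligible errors. With (10),
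$$|\bar JZ|_*\lesssim\lambda^5+\lambda^{-3/2}\chi,\qquad\mathbb Eh_K((I-\bar J)Z)\lesssim\lambda^5d+\lambda^{-3/2}\omega.\tag{11}$$

**Update.** Draw a second sample at each step, and average half the outer product of the difference of the two. For exact samples, martingale Bernstein bounds on a net give operator-norm error $O(\sqrt{d/n})$. The sampling error adds $O(\lambda^3/\sqrt\Gamma)$, with probability $1-\lambda^{-3}$.

We obtain $0\preceq\hat J\preceq I$ with $\|\hat J-\bar J\|\le\lambda^{-2}$, so (11) also holds for $\hat J$. Replace the matrix by $I+\hat J^2$. Since $(1+\nu^2)^{-1/2}\le0.9+(1-\nu)$ on $[0,1]$,
$$\chi_{\rm new}\le(1+1/\lambda)\chi+C\lambda^5,\qquad\omega_{\rm new}\le0.95\,\omega+C\lambda^5d.$$
After $\lambda$ rounds, $\chi\lesssim\lambda^6$ and $\omega\lesssim\lambda^5d$.

Make one more run, and let $\bar z$ be the average of its outputs $\check x$. With probability $1-O(\lambda^{-2})$, we have $\mathbb EF(\bar z+\lambda^{-7}Z)\le\lambda^2\ell$. Shrink this Gaussian toward $x_0$ by the factor $\lambda^{-3}$. The result is $\ell$-round.

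We used $\widetilde O(d)$ samples, each costing $\widetilde O(d^2/\ell^2)$ evaluations. ∎

### B.2 Proof of Proposition 2

**The monitor.** To *center* is to set $c\leftarrow\hat m$ as long as $\|\hat m-c\|_A>4k$. To *stabilize* a plain state is to do the following.

1. Open an episode, with $Q$ given by (7).
2. Center and probe. If the probe returns a direction $u$, widen along $\delta u$ and repeat this step.
3. If the episode made no widening, stop. Otherwise close it, using Lemma 8(a), and go to step 1.

A stabilized state is plain, with $\|m-c\|_A\le5k$ and $J\preceq(1-\delta_0)I$. We begin by stabilizing the initial state.

If the monitor exceeds $\mathcal N$ moves or a budget of $\widetilde O(k)$ samples, it is switched off and the chain continues alone. In the analysis, we also switch it off at the first failure of any event declared likely below.

**The chain.** The chain has a matrix $\widetilde\Sigma\succeq\Sigma$, which receives every widening of the monitor. Before each round, it also receives $\hat m_i\hat m_i^\top/k^2$ for the current state and each of its ancestors. For all these states,
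$$\|m_i\|_{\widetilde\Sigma^{-1}}\le2k.\tag{12}$$

The potential of the chain is $U(u)=(\varrho d/\Delta)\,\mathbb EF(\Pi(u))$. Initially $\Pi(u)=(1-\tilde\kappa)u+\tilde\kappa(z+Z)$.

By Lemma 5(a), each vector added to $\widetilde\Sigma$ has the form $w=t(o-o')$, with $t=\widetilde O(1/k)$ and known points $o,o'\in K_{7\ell}$. When $w$ is added, we set
$$\Pi\leftarrow(1-\tilde a)(\Pi+\tilde\kappa sw)+\tilde a(o+o')/2,\qquad\tilde a=\tilde\kappa t\lambda,$$
with a fresh $s\sim N(0,1)$. This keeps the smoothing radius at least $\tilde\kappa$ relative to $\widetilde\Sigma$. By convexity, it raises $\mathbb EF(\Pi(u))$ by at most $C\tilde a\ell$, for every $u$.

At most $\widetilde O(k)$ vectors are added. We can thus take $1/\tilde\kappa=\widetilde O(\ell/\Delta)$ so that the increases of $U$ sum to at most $d$, and
$$U\le(\varrho d/\Delta)F+d.$$

Start with $u_0$ uniform in a ball of inverse polynomial radius around $0$. Round $j=1,\dots,n$, where $n=\varrho k$, is as follows.

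1. Draw $y_j\sim N(u_{j-1},\widetilde\Sigma/k)$.
2. Apply Lemma 3 to $U$, with center $y_j$ and $h=1/k$, in the coordinates of $\widetilde\Sigma$. Call the outputs $u_j$ and $\check u_j$.
3. Set $\xi_j=\widetilde\Sigma^{-1}(u_j-y_j+N(0,\widetilde\Sigma/k))$.
4. Produce a copy $\xi_j'$ of $\xi_j$, independent of it given $y_j$. *Accept* the round if $\|\xi_j'\|_\Sigma\le d$ and the test of Lemma 8(c) finds $\mathsf H(\xi_j')$ small. Keep only this bit.
5. If the round is accepted, set $\theta\leftarrow\theta+\xi_j$ and stabilize.

The output is the mean of $\Pi(\check u_j)$, with the map $\Pi$ of round $j$, for a uniformly random $j$.

**Step 1: the increments are nearly Gaussian.** Let $\mathsf K_j$ be the KL divergence from the law of $\xi_j$, given the monitor's past, to $N(0,2\widetilde\Sigma^{-1}/k)$. We claim
$$\mathbb E\sum_j\mathsf K_j\lesssim\varrho d.\tag{13}$$

Suppose first that the $u_j$ are exact samples. The density of $u_0$ is at most $e^{C\varrho d}e^{-U}$. Apply Lemma 1 in each round, for each fixed past of the monitor. The changes of $U$ cost a total factor $e^d$. Each acceptance bit costs a factor $2$ relative to a fair coin.

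At the end, integrate out $u_n$, using $\int e^{-U}\le e^{C\lambda d}$. The monitor's history then has density at most $e^{C\varrho d}$ relative to the process driven by Gaussian increments and fair bits.

For approximate samples, recall that $u_j$ is used only after adding Gaussian noise of covariance at least $\widetilde\Sigma/k$. So each round adds $O(1/\Gamma)$ to the KL divergence between the actual and the exact process. The chain rule gives (13).

**Step 2: the increments barely raise the potential.** At a stabilized state, put
$$D(\xi)=\Phi(\theta+\xi)-\Phi(\theta)-\langle m,\xi\rangle,\qquad I_j=D(\xi_j)+\|\xi_j\|_\Sigma^2+\sum_i|\langle m_i,\xi_j\rangle|.$$
The sum is over the states in (12).

Under the Gaussian reference law, $\xi$ has covariance at most $2Q/(\varrho^2k)$. Convexity of $t\mapsto\mathbb E\Lambda(tY)$ and Lemma 5(b) give $\mathbb ED\le k$.

The function $D$ is convex, nonnegative and $k$-smooth. So $\sqrt D$ is $\sqrt{k/2}$-Lipschitz, and Gaussian concentration gives $\mathbb Ee^{D/8}\le e^{Ck}$. By (12), each other term of $I_j$ satisfies the same bound. The Donsker–Varadhan inequality and (13) yield
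$$\mathbb E\sum_jI_j\lesssim\lambda\varrho d.$$
In particular, $\sum_jI_j\le\varrho^2d/\lambda$ with probability $1-O(1/\lambda)$.

Given $y_j$, an exact increment concentrates at scale $\sqrt{2/k}$, and $\mathsf H$ is $k$-Lipschitz. The sampling error exceeds $1$ with probability at most $1/(k\Gamma)$. So, with probability $1-O(1/\lambda)$, in all rounds we have $|\mathsf H(\xi_j)-\mathsf H(\xi_j')|\le3k$, and the norms of $\xi_j$ and $\xi_j'$ differ by at most $3$.

Since $\mathsf H^2\le2kD$, a rejected round has $I_j\gtrsim\lambda^4k$. Thus at most $n/\lambda$ rounds are rejected, with probability $1-O(1/\lambda)$.

An accepted round has $\mathsf H(\xi_j)\le3\lambda^2k$. By concentration, $\mathbb E\|m_{Y+\xi_j}-m_Y\|^2\lesssim\lambda^3\varrho k^2$. By Lemma 4(a), $J$ changes by less than $\delta_0/2$. So Lemma 4(b) applies just after the update of $\theta$, and
$$G_{\rm new}\le G+I_j+2\lambda^6k/\delta_0,\qquad|\Phi_{\rm new}-\Phi|\le I_j.\tag{14}$$

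**Step 3: the monitor makes few moves.** We show by induction that every state is regular. Initially $-C\lambda d\le\Phi\le G\lesssim\varrho\lambda Bd$.

By Lemmas 4(d) and 5(d), all widenings together raise $G$ by $O(d)$. With (14),
$$G\lesssim\varrho^2d/\lambda\tag{15}$$
at all times. Also $G\ge-C\lambda d$ by (5).

By Lemma 7(b), the masses of the heavy episodes therefore satisfy $\delta^2\varrho^2k\sum p\lesssim\varrho^2d$. Closing them lowers $\Phi$ by $O(\varrho^2d/\delta^2)$ in total.

The other moves affect $\Phi$ as follows.

- A centering move gains at least $\|m-c\|_A^2/4k\ge k$, by (4).
- A widening inside an episode gains at least $\delta^3\varrho^2k/10\ge k$, by Lemma 6.
- Closing a light episode loses at most a tenth of what that episode gained, by Lemma 7(a).
- All changes of $V$ together lose at most $d$.

By Lemma 5(a), $\Phi\lesssim\varrho^2d$. Hence the gains sum to $O(\varrho^2d/\delta^2)$, and $\Phi\ge-C\varrho^2d/\delta^2$. The number of moves, including the widenings made on closing, is $O(\varrho^2d/(\delta^2k))$, which is less than $\mathcal N$. This closes the induction.

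A state with $v_t>6$ is followed by a centering move, so also $\sum_tv_t^2=\widetilde O(k)$.

**Step 4: cost.** Fix a level $r$. The states of higher level cut the sequence of states into blocks, each of length at most $\lambda2^r$. A state has level $r$ with probability $2^{-r}$, and its parent is then the state $i$ that opens its block.

That state $i$ is among those in (12) in every round of the block. By Lemma 9, $\mathcal V_{ij}/k^2$ is thus at most $\widetilde O(1)$ times the sum of three terms:

- the gains and the quantities $I$ of the block, divided by $k$;
- the count $n_{ij}$;
- $v_j$ times the sum of $v_t$ over the block.

Moreover, $2^{-r}(\sum_{\rm block}v_t)^2\lesssim\lambda\sum_{\rm block}v_t^2$. Summing over blocks and levels, tracking takes $\widetilde O(k)$ samples in expectation. Lemma 8 adds $\widetilde O(1)$ samples per move or round.

So the sample budget suffices with probability $1-1/\lambda$. The monitor uses $\widetilde O(k\cdot kd^2/\ell^2)=\widetilde O(d^3/\ell^2)$ evaluations. By Lemma 3, the chain uses
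$$n\cdot\widetilde O\Big(\frac{d^2}{k\Delta^2\tilde\kappa^2}\Big)=\widetilde O\Big(\frac{d^2\ell^2}{\Delta^4}\Big).$$

**Step 5: the chain makes progress.** Let $\mathbb E_j$ condition on the whole past, on $y_j$ and on the acceptance bit. Norms below are those of $\widetilde\Sigma^{-1}$ in round $j$. Put
$$\gamma_j=\mathbb E_jU(\check u_j)\ge0,\qquad r_j=\tfrac12\big(\|y_j\|^2-\mathbb E_j\|u_j\|^2\big).$$
Applying (2) at $x^*$ and at $0$ gives
$$\mathbb E_j\langle\xi_j,x^*\rangle\ge(\gamma_j-Cd)/k-r_j,\qquad r_j\ge-C\varrho d/k.$$
Since $\widetilde\Sigma$ increases, telescoping gives $\mathbb E\sum_jr_j\lesssim\varrho d$.

By (5) and (15), $\langle\theta,x^*\rangle\lesssim\varrho^2d/\lambda$. The martingale part of this sum has variance $O(\varrho B^2d^2)$. So there is an event $\mathcal G$, of probability $1-O(1/\lambda)$, on which at most $n/\lambda$ rounds are rejected and
$$\sum_{j\ \rm accepted}\mathbb E_j\langle\xi_j,x^*\rangle\lesssim\varrho^2d/\lambda.$$

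Use the lower bound on $r_j$ for the rejected rounds and outside $\mathcal G$. This gives $\mathbb E[\mathbf 1_{\mathcal G}\sum_{\rm accepted}r_j]\lesssim\varrho^2d/\lambda$. Consequently
$$\frac1n\,\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_{j\ \rm accepted}\gamma_j\Big]\lesssim\frac{\varrho d}\lambda.$$
By Markov's inequality, a uniformly random $j$ has $U(\check u_j)\le\varrho d/4$ with probability at least $1/2$. By Jensen's inequality, the output then has $F\le\Delta/4$. ∎

### B.3 Proof of Theorem 1

Smoothing $F$ with covariance $c\Delta^2I/d$ changes it by at most $\Delta/4$. The one-point gradient estimator of this smoothing has second moment $O(d^2/\Delta^2)$ on $\mathbb B^d$. So projected gradient descent, repeated and validated, performs step 1 with $\widetilde O(d^2/\Delta^4)$ evaluations, as in [3]. This proves the theorem for $\varepsilon\ge d^{-1/4}/10$.

Otherwise, the first pass of the loop has $\ell=1$, and $(x_0,cI/d)$ is $1$-round by Lemma 2. Later passes use Proposition 1.

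In each pass, some run of Proposition 2 achieves $F\le\Delta/4$, except with negligible probability. Estimating the candidates' values to within $\Delta/8$ selects one with $F\le\Delta/2$.

A pass costs $\widetilde O(d^{5/2}/\Delta^2)$, and these costs sum to $\widetilde O(d^{5/2}/\varepsilon^2)$. There are at most $\lambda$ passes, so the failure probability is $O(1/\lambda)$. By Lemma 2, the final projection does not increase the error. ∎

### B.4 Proof of Theorem 2

We use a variant of the hidden-tube construction of [12], in dimension $2d$. Let $s=\min\{d^{1/4},1/(5\varepsilon)\}$. Let $W\in\mathbb R^{d\times d}$ and $u\in\mathbb R^d$ be independent and standard Gaussian. Put
$$10f(x,y)=\max\Big\{\|y-Wx/\sqrt d\|,\ \ 2\varepsilon-\frac{\langle u,x\rangle}{s\sqrt d},\ \ 10\|(x,y)\|-50s\varepsilon\Big\}.$$

Except with probability $e^{-\Omega(d)}$, we have $\|W\|\le3\sqrt d$ and $\|u\|/\sqrt d\in[0.9,1.1]$. The exceptional event contributes $o(1)$ to the expectations below. Outside it:

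- $f$ satisfies Assumption 1, and $10\min f\le1.2\varepsilon$;
- a point with $10f\le1.5\varepsilon$ has $\langle u,x\rangle\ge\|x\|\sqrt d/12>0$;
- the first two branches are active only if $\|x\|\le10s\varepsilon$;
- the second branch is active only *in the tube* $\|y-Wx/\sqrt d\|\le13\varepsilon$.

Consider $n=c_1d^2s^2/\varepsilon^2$ queries. The Gaussian log-Sobolev inequality, applied to the posterior, bounds mutual information by half the trace of the Fisher information. So the information about $W$ in the transcript is at most $Cns^2\varepsilon^2/d\lesssim c_1d^2$.

Build a subspace $\mathcal E$ along the queries. Add $x$ to it whenever the query is in the tube and $\operatorname{dist}(x,\mathcal E)>C_1\varepsilon$.

If $W$ were independent of the transcript, a given sequence of $t$ such queries would lie in the tube with probability at most $(C/C_1)^{dt}$. For large $C_1$, a union bound would give $\mathbb P(\dim\mathcal E\ge t)\le e^{-dt}$. The Donsker–Varadhan inequality therefore gives $\mathbb E\dim\mathcal E\lesssim1+c_1d$. Finally, add the $x$-part of the output to $\mathcal E$.

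Let $\mathsf S_t$ be the score in $u$ after $t$ queries. When a new unit vector $e\perp\mathcal E$ is added, integration by parts in the posterior gives $\mathbb E\langle u,e\rangle^2\le2+\mathbb E\langle\mathsf S_t,e\rangle^2$, conditionally on $W$ and the transcript.

That addition removes $\langle\mathsf S_t,e\rangle^2$ from $\|P_{\mathcal E^\perp}\mathsf S_t\|^2$. Each query adds at most $C_1^2\varepsilon^2/(s^2d)$ to its expectation. Hence
$$\mathbb E\|P_{\mathcal E}u\|^2\le2\,\mathbb E\dim\mathcal E+c_1C_1^2d+o(1)\lesssim1+c_1d.$$
Accuracy $0.03\varepsilon$ requires $\|P_{\mathcal E}u\|^2\ge d/144$. For small $c_1$, this has probability below $2/3$. Rescaling $\varepsilon$ and $d$ concludes the proof. ∎

## Appendix C. Limitations

The algorithm is meant to establish the rate. Its logarithmic factors are very large, and we did not optimize them. We count evaluations only, and we ran no experiments. The guarantee concerns the returned point for a fixed objective. It does not bound cumulative regret, since the monitor queries points far above the target level.
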